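\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\Dinf{\Delta_\infty}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Critical sets for the infinity Laplacian]
{Critical sets and the Morse--Sard property for the infinity Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical set of a nonconstant infinity harmonic function in a
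domain of $\R^n$ has dimension at most $n-2$, and that all its level sets have
locally finite area. The set of critical values is negligible if $n\le 3$, whereas
it may contain an interval if $n\ge5$. For the torsion problem $-\Dinf u=1$ in an
arbitrary bounded domain, the critical set has dimension at most $n-1$, and the
Morse--Sard property holds in the plane but fails in a $C^{1,1}$ domain of $\R^4$.
Both dimension bounds are sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the critical points of viscosity solutions to the equation
\begin{equation}\label{f:harm}
-\Dinf u=0\qquad\text{in }\Omega
\end{equation}
and to the torsion problem
\begin{equation}\label{f:tors}
\begin{cases}
-\Dinf u=1&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is open, $n\geq2$, and
$\Dinf u=\langle\nabla^2u\,\nabla u,\nabla u\rangle$. We ask how large the set
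$\Crit(u):=\{\nabla u=0\}$ can be, and how large its image under $u$ can be.

The infinity Laplacian is elliptic only in the direction of the gradient, so at a
critical point it degenerates completely. Crasta and Fragal\`a \cite{CFd,CF} studied
\eqref{f:tors} and the associated Serrin problem in convex domains, by following a
$P$-function along the gradient flow until it reaches $\Crit(u)$. In their setting
a power of $u$ is concave, and hence $\Crit(u)$ is just the set of maximum points.
In \cite{CF} they raise the problem of non-convex domains, where this description
is lost.

For \eqref{f:harm} the question goes back to Aronsson. Nonconstant $C^2$ solutions
have no critical points (\cite{Ar68} for $n=2$, \cite{Yu} in general), but viscosity
solutions may have them, as shown by
\begin{equation}\label{f:aron}
|x_1|^{4/3}-|x_2|^{4/3},
\end{equation}
one of the quasi-radial solutions found in \cite{Ar84}. Continuity of the gradient
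was proved in the plane by Savin \cite{Sa} and Evans--Savin \cite{ES}. In higher
dimensions, after the differentiability theorem of Evans--Smart \cite{ESm}, it was
obtained in the recent preprint \cite{OAI}. Concerning the critical set, Xu
\cite{Xu} has shown that it is discrete when $n=2$. His proof rests on a planar
duality with the inverse mean curvature flow. For $n\ge3$, potentials of convex rings
have no critical points \cite{PZZ}, but we know of no bound in the literature for
general solutions. The theory for linear equations \cite{HS,CNV} does not apply,
since it starts from Almgren's frequency formula.

Our results are the following.

\begin{itemize}
\item[--] Theorem \ref{t:size} shows that, in every dimension, the critical set of a
nonconstant infinity harmonic function has codimension at least two, and that the
area of its level sets is locally bounded. The constants depend only on a doubling
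ratio.

\smallskip
\item[--] Theorem \ref{t:sard} shows that the Morse--Sard property depends on the
dimension. It holds for $n\le3$, although solutions are far less smooth than Sard's
theorem requires, and it fails for $n\ge5$.

\smallskip
\item[--] Theorem \ref{t:tors} treats problem \eqref{f:tors} without any convexity
assumption. In particular, the single critical value of the convex case may be
replaced by a whole interval.
\end{itemize}

As in \cite{CFd,CF}, the main tool is a $P$-function. Ours is the first integral of
the quasi-radial solutions of \cite{Ar84}; the idea of comparing a gradient with
that of a model solution is familiar from eigenvalue estimates, see \cite{Kr}. We
show that this $P$-function obeys a maximum principle, which replaces the frequency
formula, and that it cannot attain its maximum only along a line, which yields
codimension two. The final covering argument follows the scheme of \cite{CNV}.

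Two questions remain open: whether the Morse--Sard property holds for
\eqref{f:harm} when $n=4$, and whether $\cH^{n-2}(\Crit(u))$ is locally finite.

Section \ref{secprel} lists the known facts we use. Section \ref{secmain} contains
the theorems and derives their positive parts from five propositions, which are
proved in Section \ref{secapp}. The counterexamples are built in Section
\ref{secex}.

\section{Preliminaries}\label{secprel}

Let $f\in\{0,1\}$. A continuous function $u$ is a \emph{viscosity subsolution}
(resp.\ \emph{supersolution}) to $-\Dinf u=f$ if $-\Dinf\varphi(x)\le f$ (resp.\
$\ge f$) whenever $\varphi\in C^2$ touches $u$ from above (resp.\ below) at $x$. A
\emph{solution} is both, and solutions with $f=0$ are called \emph{infinity
harmonic}. In a bounded open set, the comparison principle holds for $f=1$ and
problem \eqref{f:tors} has a unique solution \cite{LW}. We write
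$A[\xi]:=\langle A\xi,\xi\rangle$, and
\[
M(x,r):=\max_{\overline B_r(x)}|u-u(x)|.
\]

We use two facts about infinity harmonic functions. The first is the interior
estimate of \cite[Theorem 1.1]{OAI} (see \cite{ES} for $n=2$): there are
$\alpha=\alpha(n)>0$ and $C=C(n)$ such that, if $u$ is infinity harmonic in $B_r$,
then $u\in C^1(B_r)$ and
\begin{equation}\label{f:c1a}
r\,\|\nabla u\|_{L^\infty(B_{r/2})}+r^{1+\alpha}[\nabla u]_{C^{0,\alpha}(B_{r/2})}
\le C\osc_{B_r}u .
\end{equation}
This is the only result from a preprint on which our proofs depend.

The second comes from comparison with cones \cite{CEG,Cr}. If $u$ is infinity
harmonic near $\overline B_r(x)$, then its maximum on this ball is attained at some
$y\in\partial B_r(x)$, and
\begin{equation}\label{f:cones}
|\nabla u(x)|\le\frac{u(y)-u(x)}{r}\le|\nabla u(y)|.
\end{equation}
The middle term is nondecreasing in $r$. The same holds for $-u$, so $M(x,r)/r$ is
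nondecreasing.

Problems \eqref{f:harm} and \eqref{f:tors} are linked by a separation of variables,
as in \eqref{f:aron}. Set
\[
w(t):=c_0|t|^{4/3},\qquad c_0:=3^{4/3}/4,\qquad\text{so that }(w')^2w''=1\text{ for }t\ne0.
\]

\begin{lemma}\label{l:lift}
If $-\Dinf u=1$ in $\Omega$, then $U(x,t):=u(x)+w(t)$ is infinity harmonic in
$\Omega\times\R$.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $U$ at $(x_0,t_0)$. If $t_0=0$, it can only touch from below.
Then $\varphi_t=0$, and $\Dinf\varphi=\Dinf\varphi(\cdot,0)\le-1$.

If $t_0\ne0$, set $\chi:=\varphi-w$, $p:=\nabla_x\chi$ and $\xi:=(p,w'(t_0))$. At the
touching point, $\chi_t=0$ and $\Dinf\varphi=\nabla^2\chi[\xi]+1$. If $p\neq0$, the
restriction of $\chi$ to the hyperplane $t=t_0+w'(t_0)\,p\cdot(x-x_0)/|p|^2$ is a test
function for $u$ with infinity Laplacian $\nabla^2\chi[\xi]$, which gives the
required sign. If $p=0$, then $\chi(\cdot,t_0)$ cannot touch $u$ from below. So
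$\varphi$ touches from above, and $\nabla^2\chi[\xi]=(w')^2\chi_{tt}\ge0$.
\end{proof}

\section{Results}\label{secmain}

We estimate not only the critical set, but also the set of points which look
critical at a given scale.

\begin{definition}
We denote by $\cC_r(u)$ the set of points $x$ such that
$\overline B_r(x)\subset\Omega$ and
\[
\max_{\overline B_r(x)}|\nabla u-\nabla u(x)|\ge\tfrac12|\nabla u(x)|.
\]
\end{definition}

Away from $\partial\Omega$, these sets decrease to $\Crit(u)$ as $r\downarrow0$.

\begin{theorem}\label{t:size}
Let $u$ be infinity harmonic in $B_5\subset\R^n$, with
$0<\osc_{B_4}u\le\Lambda\osc_{B_1}u$.
\begin{itemize}
\item[(i)] For every $d>n-2$ and $r\in(0,1]$, the set $\cC_r(u)\cap B_1$ can be
covered by $C(n,d,\Lambda)\,r^{-d}$ balls of radius $r$.
\item[(ii)] For every $c\in\R$, it holds $\cH^{n-1}(\{u=c\}\cap B_1)\le C(n,\Lambda)$.
\end{itemize}
Moreover, if $u$ is any nonconstant infinity harmonic function in a connected open
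set, then compact subsets of $\Crit(u)$ have upper Minkowski dimension at most
$n-2$, and all level sets of $u$ have locally finite $\cH^{n-1}$ measure.
\end{theorem}

\begin{theorem}\label{t:sard}
If $n\le3$, the critical values of every infinity harmonic function form a set of
measure zero. If $n\ge5$, there is an infinity harmonic function in a domain of
$\R^n$ whose set of critical values contains a nondegenerate interval.
\end{theorem}

\begin{theorem}\label{t:tors}
Let $\Omega\subset\R^n$ be bounded and open, and let $u$ solve \eqref{f:tors}. Then
compact subsets of $\Crit(u)$ have upper Minkowski dimension at most $n-1$. If $n=2$,
the critical values of $u$ form a set of measure zero. If $n\ge4$, there is a
connected $\Omega$ of class $C^{1,1}$ for which they contain a nondegenerate
interval.
\end{theorem}

\begin{remark}
The exponent $n-2$ is attained by \eqref{f:aron}. The exponent $n-1$ is attained when
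$\Omega$ is the $\rho$-neighbourhood of a flat $(n-1)$-dimensional disc $D$. This is
a stadium-like domain, so $u=w(\rho)-w(\dist(\cdot,D))$ by \cite{CF}, and
$\Crit(u)=D$.
\end{remark}

\begin{remark}\label{r:cantor}
The discreteness theorem of \cite{Xu} has no simple analogue in $\R^3$: the critical
set may have uncountably many connected components, see the end of Section
\ref{secex}. A dimensional threshold like that of Theorem \ref{t:tors} is known for
distance functions, whose critical values are negligible for $n\le3$ but not for
$n\geq4$ \cite{Fe}.
\end{remark}

We now describe the steps of the proof of Theorem \ref{t:size}, starting with the
$P$-function.

\begin{definition}\label{d:P}
For $\beta>1$, $z\in\R$ and $s\ge0$, set $\cR_\beta(0,0):=0$ and, otherwise,
\[
\cR_\beta(z,s)^2:=\frac{\beta-1}{\beta}\,\varrho^2+\frac{z^2}{\beta\varrho^{2\beta-2}},
\qquad\text{where }\ \varrho:=\max\Big\{|z|^{1/\beta},\,(s/\beta)^{1/(\beta-1)}\Big\}.
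\]
The \emph{$P$-function of $u$ with centre $x$} is defined for $y\ne x$ by
\[
P_\beta(y;x):=\inf\Big\{K>0:\ \cR_\beta\Big(\frac{u(y)-u(x)}K,\frac{|\nabla u(y)|}K\Big)
\le|y-x|\Big\},
\]
and we set $k_\beta(x,r):=\max_{\partial B_r(x)}P_\beta(\cdot\,;x)$.
\end{definition}

For instance, the function \eqref{f:aron} in $\R^2$ has $P_{4/3}(\cdot\,;0)\equiv1$.

\begin{proposition}\label{p:max}
Let $u$ be infinity harmonic near $\overline B_{r_2}(x)$. For $\beta>1$ and
$0<r_1<r<r_2$,
\[
k_\beta(x,r)\le\max\{k_\beta(x,r_1),\,k_\beta(x,r_2)\}.
\]
\end{proposition}

\begin{proposition}\label{p:three}
Under the same assumptions,
\[
\frac{M(x,r)}{r^\beta}\le6\max\Big\{\frac{M(x,r_1)}{r_1^\beta},\,
\frac{M(x,r_2)}{r_2^\beta}\Big\}.
\]
In particular, if $M(x,r_1)=0$, then $u$ is constant in $B_{r_2}(x)$.
\end{proposition}

Thus $\log M(x,r)$ is a convex function of $\log r$ up to a bounded error, and at
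most scales $M(x,r)$ behaves like a power. Rescaling at such scales produces entire
solutions, to which the next two statements apply.

\begin{proposition}\label{p:line}
Let $v$ be infinity harmonic in $\R^n$, and assume that $P_\beta(\cdot\,;0)\le1$. If
the set $\{P_\beta(\cdot\,;0)=1\}$ is not empty, it contains two linearly independent
vectors.
\end{proposition}

\begin{proposition}\label{p:entire}
Let $v$ be a nonconstant infinity harmonic function in $\R^n$, and let $\beta>1$.
Then the set
\[
S:=\Big\{x\in\R^n:\ \sup_{r>0}r^{-\beta}M(x,r)<\infty\Big\}
\]
is contained in countably many Lipschitz graphs of dimension $n-2$.
\end{proposition}

Let us say that $u$ is \emph{$(\e,N)$-pinched at $(x,r)$} if it is infinity harmonic
near $\overline B_{r/\e}(x)$, $M(x,r)>0$, and for some $\beta\in[1,N]$
\begin{equation}\label{f:pinch}
\frac{\rho^\beta}{10}\le\frac{M(x,\rho r)}{M(x,r)}\le10\,\rho^\beta
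\qquad\forall\rho\in[\e,1/\e].
\end{equation}

\begin{proposition}\label{p:cover}
Given $n$, $N$ and $d>n-2$, there is $\e\in(0,1/2)$ with the following property. Let
$G\subset\cC_r(u)$ be contained in a ball of radius $r$, and let $u$ be
$(\e,N)$-pinched at $(x,r)$ for every $x\in G$. Then $G$ can be covered by balls of
radii $2^{-j_i}r$, where the $j_i$ are integers such that
\[
\e\le2^{-j_i}\le\tfrac12,\qquad\sum_i2^{-j_id}\le1.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:size}]
(i) Let $x\in B_1$. We have $M(x,2)\ge\frac12\osc_{B_1}u>0$ and
$M(x,3)\le2\Lambda M(x,2)$. By Proposition \ref{p:three}, the function
$f(t):=\log M(x,e^t)$ is finite on $(-\infty,\log3]$. Its chords have slope at least
$1$, because $M(x,r)/r$ is nondecreasing. Taking $\beta$ equal to this slope, we see
that $f$ exceeds none of its chords by more than $\log6$ (for slope $1$ this follows
directly from the monotonicity). Hence the convex envelope $\bar f$ of $f$ satisfies
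\[
f-\log6\le\bar f\le f.
\]
Since $\bar f(t)\le t+C$, the slopes of $\bar f$ are at least $1$. On
$(-\infty,\log2]$ they are at most $N:=\log(12\Lambda)/\log(3/2)$.

Let $\e$ be given by Proposition \ref{p:cover}, and set $T:=\log(1/\e)$. Suppose that
$r\le2\e$ and that the slope of $\bar f$ varies by at most $1/(2T)$ on
$[\log r-T,\log r+T]$. Then \eqref{f:pinch} holds, because $6\sqrt e<10$. The slope
being monotone, there is $J=J(\e,N)$ such that, for each $x\in B_1$, $u$ is
$(\e,N)$-pinched at $(x,2^{-j})$ for all but at most $J$ integers $j\ge0$.

It suffices to consider $r=2^{-\ell}$. We split $\cC_r(u)\cap B_1$ into at most
$(\ell+1)^J$ classes, according to the set $I$ of exceptional indices $j<\ell$. Fix a
class $E$, and let $a_j$ be the least number such that the part of $E$ in any ball of
radius $2^{-j}$ can be covered by $a_j$ balls of radius $r$. Let $C_n$ be the number
of balls of radius $1/2$ needed to cover $B_1$. We claim that
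\[
a_j\le\e^{-d}\,C_n^{\,\#\{i\in I:\,i\ge j\}}\,2^{(\ell-j)d}
\qquad\text{for }0\le j\le\ell+\log_2(1/\e).
\]
For $j\ge\ell$ this is true because $a_j\le1$. We proceed by descending induction. If
$j\in I$, then $a_j\le C_na_{j+1}$. If $j<\ell$ and $j\notin I$, then
$E\subset\cC_{2^{-j}}(u)$, and Proposition \ref{p:cover} gives
$a_j\le\sum_ia_{j+j_i}$. In both cases the claim follows.

So $\cC_r(u)\cap B_1$ is covered by $C(\ell+1)^Jr^{-d}$ balls of radius $r$. As
$d>n-2$ is arbitrary, the factor $(\ell+1)^J$ can be dropped.

\smallskip
(ii) If $x\in B_1\setminus\cC_r(u)$ and $y,y'\in B_r(x)$ satisfy $u(y)=u(y')$, then
integration along $[y,y']$ gives
$|\nabla u(x)\cdot(y-y')|\le\frac12|\nabla u(x)||y-y'|$. Thus $\{u=c\}\cap B_r(x)$ lies
in a $1$-Lipschitz graph, and has area at most $C(n)r^{n-1}$.

Take $d=n-3/2$. By (i), the set $B_1\cap\cC_{2^{-j}}(u)\setminus\cC_{2^{-j-1}}(u)$ is
covered by $C2^{jd}$ balls of radius $2^{-j-1}$ centred at points of this set. It
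therefore contributes at most $C2^{-j/2}$ to the area of $\{u=c\}$. Likewise
$B_1\setminus\cC_1(u)$ contributes at most $C$, and $\cH^{n-1}(\Crit(u)\cap B_1)=0$ by
(i). We conclude by summing over $j$.

\smallskip
Finally, by Proposition \ref{p:three}, a nonconstant infinity harmonic function in a
connected open set has positive oscillation on every ball. So (i) and (ii) apply,
after rescaling, around each point.
\end{proof}

\begin{proof}[Proof of the positive parts of Theorems \ref{t:sard} and \ref{t:tors}]
Let $u$ be infinity harmonic. We may assume that $\Omega$ is connected and $u$ is not
constant. By \eqref{f:c1a}, the oscillation of $u$ on a ball of radius $r$ containing
a critical point is $O(r^{1+\alpha})$, locally uniformly. By Theorem \ref{t:size},
the set of critical values then has Hausdorff dimension at most $(n-2)/(1+\alpha)$,
which is less than $1$ for $n\le3$.

If $u$ solves \eqref{f:tors}, the function $U$ of Lemma \ref{l:lift} is infinity
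harmonic in dimension $n+1$ and is not constant on any component. It satisfies
$\Crit(U)=\Crit(u)\times\{0\}$ and has the same critical values as $u$. It remains
to apply to $U$ what we have just proved.
\end{proof}

\section{Proofs of intermediate results}\label{secapp}

\subsection{Two lemmas on gradient bounds}

The first lemma is a Bernstein-type inequality. Since $u$ need not be $C^2$, we
prove it by doubling the variables.

\begin{lemma}\label{l:bern}
Let $u$ be infinity harmonic near $x_0$, with $s:=|\nabla u(x_0)|>0$, and set
$\nu:=\nabla u(x_0)/s$. Let $F(x,z,s)$ be of class $C^2$ near $(x_0,u(x_0),s)$, with
$F_s>0$. Assume that $x\mapsto F(x,u(x),|\nabla u(x)|)$ has a local maximum at $x_0$.
Then, at $(x_0,u(x_0),s)$,
\begin{equation}\label{f:bern}
\dot F=0,\qquad|F_x|^2-s^2F_z^2\ge sF_s\ddot F,
\end{equation}
where dots denote derivatives at $t=0$ along $t\mapsto(x_0+t\nu,\,u(x_0)+ts,\,s)$.
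\end{lemma}

\begin{proof}
Define $\Gamma(x,z)$ implicitly by $F(x,z,\Gamma)=F(x_0,u(x_0),s)$. Then
$|\nabla u|\le\Gamma(x,u)$ near $x_0$, with equality at $x_0$.

Let $y_\pm\in\partial B_r(x_0)$ maximize $\pm u$ on $\overline B_r(x_0)$. As $r\to0$ we
have $y_\pm=x_0\pm r\nu+o(r)$ and $u(y_\pm)=u(x_0)\pm rs+o(r)$. By \eqref{f:cones},
$\Gamma(y_\pm,u(y_\pm))\ge s$. Hence $\dot\Gamma=0$, that is, $\dot F=0$.

Set $G(x,z):=\frac12\Gamma(x,z)^2+|x-x_0|^4$ and, for small $\delta>0$,
\[
u_1(x):=u(x)-\tfrac\delta2G(x,u(x)),\qquad u_2(x):=u(x)+\tfrac\delta2G(x,u(x)).
\]
Fix a small closed ball $B$ centred at $x_0$, and let $(x_1,x_2)$ maximize
\[
u_1(x_1)-u_2(x_2)-\frac{|x_1-x_2|^2}{2\delta}
\]
over $B\times B$. The pair $(x_0+\delta s\nu,x_0)$ shows that the maximum is at least
$o(\delta)$, and so $|x_1-x_2|=O(\delta)$. By the mean value theorem and the
continuity of $\nabla u$, the maximum is at most
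\[
\delta\big(\tfrac12|\nabla u(x_1)|^2-G(x_1,u(x_1))+o(1)\big)
\le\delta\big(-|x_1-x_0|^4+o(1)\big).
\]
Therefore $x_1,x_2\to x_0$ as $\delta\to0$.

Put $p_i:=\nabla u(x_i)$, and let
\[
Z_i:=G_x+G_zp_i,\qquad Q_i:=\nabla^2G[(p_i,|p_i|^2)],
\]
evaluated at $(x_i,u(x_i))$. Since $\nabla u_1(x_1)=\nabla u_2(x_2)$, we have
$p_1-p_2=\frac\delta2(Z_1+Z_2)$. For every $\eta>0$, the theorem on sums
\cite[Theorem 3.2]{CIL} provides matrices $X_1$, in the closed superjet of $u_1$ at
$x_1$, and $X_2$, in the closed subjet of $u_2$ at $x_2$, such that
\[
X_1[p_1]-X_2[p_2]\le\frac{1+\eta}\delta|p_1-p_2|^2=\frac{(1+\eta)\delta}4|Z_1+Z_2|^2.
\]
The map $z\mapsto z-\frac\delta2G(x,z)$ is increasing. So each test function for $u_1$
has the form $\psi=\varphi-\frac\delta2G(\cdot,\varphi)$, where $\varphi$ is a test
function for $u$, and
\[
\nabla^2\psi[\nabla\varphi]=\big(1-\tfrac\delta2G_z\big)\Dinf\varphi
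-\tfrac\delta2\nabla^2G[(\nabla\varphi,|\nabla\varphi|^2)].
\]
This gives $X_1[p_1]\ge-\frac\delta2Q_1$, and in the same way
$X_2[p_2]\le\frac\delta2Q_2$. Dividing by $\delta$ and letting $\eta,\delta\to0$, we
get $|Z|^2+Q\ge0$, where $Z$ and $Q$ are the corresponding quantities at $x_0$. Since
$\dot F=0$, they satisfy
\[
|Z|^2=\frac{s^2|F_x+sF_z\nu|^2}{F_s^2}=\frac{s^2(|F_x|^2-s^2F_z^2)}{F_s^2},\qquad
Q=s^3\ddot\Gamma=-\frac{s^3\ddot F}{F_s},
\]
and \eqref{f:bern} follows.
\end{proof}

Lemma \ref{l:bern} cannot be applied to our $P$-function at points where $|u|$ touches
a radial profile, because there $F_s=0$. The next lemma deals with such points. Its
constant is sharp, by \eqref{f:aron}.

\begin{lemma}\label{l:ridge}
Let $u$ be infinity harmonic near $x_0\ne0$, and let $\phi$ be smooth near
$r_0:=|x_0|$, with $\phi',\phi''>0$. Assume that, near $x_0$,
\[
u\le\phi(|x|),\qquad|\nabla u|\le\phi'(|x|)+c\sqrt{\phi(|x|)-u},
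\]
where $0<c^2<\phi''(r_0)$. Then $u(x_0)<\phi(r_0)$.
\end{lemma}

\begin{proof}
Assume that $u(x_0)=\phi(r_0)$, so that $|\nabla u(x_0)|=\phi'(r_0)$. Set
$a:=\phi''(r_0)$ and fix $k\in(2,2a/c^2)$. For small $\delta>0$ and $\chi\in\R$ define
\[
t:=(\chi+\delta/8)_+,\qquad
E(\chi):=\frac1a\Big(\frac k2t^2+\frac23\delta^{1/2}t^{3/2}\Big),\qquad
Y:=aE'=kt+\sqrt{\delta t}.
\]
Where $t>0$, we have
\begin{equation}\label{f:Y}
YY'-3Y+2\chi=(k-1)(k-2)t+\tfrac32(k-2)\sqrt{\delta t}+\tfrac\delta4\ge\tfrac\delta4.
\end{equation}
Let
\[
F(x,z,s):=E\big(s-\phi'(|x|)\big)+z-\phi(|x|)-|x-x_0|^4,
\]
and let $x$ maximize $F(\cdot,u,|\nabla u|)$ in a fixed small closed ball centred at
$x_0$. The maximum is at least $E(0)>0$. Hence $\chi:=|\nabla u(x)|-\phi'(|x|)$
satisfies
\[
E(\chi)>\chi_+^2/c^2+|x-x_0|^4 .
\]
Thus $t>0$. Since $k/(2a)<1/c^2$, it also follows that $\chi$, $Y$ and $YY'$ are
$O(\delta)$, and that $|x-x_0|=O(\delta^{1/2})$.

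We can therefore apply Lemma \ref{l:bern} at $x$. With $\hat x:=x/|x|$, we have
$s=\phi'+\chi$, $F_z=1$, $F_s=Y/a$ and
\[
F_x=-(\phi'+E'\phi'')\hat x+O(\delta^{3/2})=-(\phi'+Y)\hat x+O(\delta^{3/2}).
\]
The condition $\dot F=0$ gives $\hat x\cdot\nu=1-O(\delta)$. Consequently
$\ddot F=(E''(\phi'')^2-\phi'')(\hat x\cdot\nu)^2+O(\delta)$, and
\[
|F_x|^2-s^2F_z^2=2\phi'\,(Y-\chi)+O(\delta^{3/2}),\qquad
sF_s\ddot F=\phi'\,(YY'-Y)+O(\delta^{3/2}).
\]
Now \eqref{f:bern} yields $YY'-3Y+2\chi\le O(\delta^{3/2})$, which contradicts
\eqref{f:Y}.
\end{proof}

\subsection{Proof of Proposition \ref{p:max}}\label{ss:barriers}

Fix $\beta>1$. We introduce two perturbations of $\cR_\beta$; the second is needed
only for Proposition \ref{p:line}. Let $\theta,\e\ge0$ be small in terms of $\beta$,
with $\theta\e=0$. For $\varrho>0$ write $\tau:=\log\varrho$, and set
\[
\phi(\varrho):=\varrho^\beta e^{-\theta\sqrt{1+\tau^2}},\qquad
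\lambda:=\frac{\varrho\phi'}\phi,\qquad
b:=-\varrho\lambda'=\theta(1+\tau^2)^{-3/2}.
\]
Then $|\lambda-\beta|\le\theta$, and
\begin{equation}\label{f:phi2}
\frac{\varrho\phi''}{\phi'}=\lambda-1-\frac b\lambda\ge\frac{\beta-1}2.
\end{equation}
In particular $\phi$ and $\phi'$ are increasing bijections of $(0,\infty)$. Fix a
smooth function $m_0(\tau)\ge0$ such that $|m_0'|\le1/2$, $m_0=0$ for $|\tau|\le1$, and
$m_0\ge1$ for $|\tau|\ge4$. For $|z|\le\phi(\varrho)$, set
\[
\zeta:=\frac z{\phi(\varrho)},\qquad m:=1-\zeta^2,\qquad q:=(m-m_0(\tau))_+,\qquad
\Psi(\varrho,z):=\varrho^2\Big(1-\frac m\lambda+\e q^2\Big).
\]
This function is increasing in $|z|$, and $(1-1/\lambda)\varrho^2\le\Psi\le\varrho^2$.
Moreover
\begin{equation}\label{f:Psirho}
\Psi_\varrho=\varrho\Big[m\Big(2-\frac2\lambda-\frac b{\lambda^2}\Big)
+2\e q\,\big(q+2\lambda\zeta^2-m_0'\big)\Big],
\end{equation}
which is positive when $m>0$, because $q\le m$. Define
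\[
\varrho(z,s):=\max\{\phi^{-1}(|z|),(\phi')^{-1}(s)\},\qquad
\cR(z,s)^2:=\Psi(\varrho(z,s),z)=\min_{\varrho\ge\varrho(z,s)}\Psi(\varrho,z),
\]
and $\cR(0,0):=0$. For $\theta=\e=0$ this is $\cR_\beta$.

The function $\cR$ is continuous, also in $\beta,\theta,\e$. It increases strictly
from $0$ to $\infty$ along each ray $\{(tz,ts):t\geq0\}$, and
$\phi^{-1}(|z|)\le\cR(z,s)\le\varrho(z,s)$. Take the centre at the origin, assume
$u(0)=0$, and define $P$ from $\cR$ as in Definition \ref{d:P}. Then $P$ depends
continuously on $(y,u(y),\nabla u(y))$ and on the parameters, and
\begin{equation}\label{f:Pbounds}
\frac{|u(y)|}{\phi(|y|)}\le P(y)\le
\max\Big\{\frac{|u(y)|}{\phi(|y|)},\frac{|\nabla u(y)|}{\phi'(|y|)}\Big\}.
\end{equation}

We call $x_0\ne0$ a \emph{contact point} of $u$ if $\cR(u,|\nabla u|)\le|x|$ near $x_0$,
with equality at $x_0$. At such a point, $\varrho$, $m$ and $q$ are evaluated at
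$(z,s)=(u(x_0),|\nabla u(x_0)|)$.

\begin{lemma}\label{l:contact}
Let $u$ be infinity harmonic.
\begin{itemize}
\item[(i)] If $\theta>0$, then $u$ has no contact points.
\item[(ii)] If $\e>0$, then $u$ has no contact point with $q>0$ and $m\le1/4$, and
none with $m=0$ and $|x_0|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Case $m>0$.} Near the contact point $\varrho=(\phi')^{-1}(s)$. We regard $\Psi$
as a function of $(z,s)$, with $\Psi_s>0$. Lemma \ref{l:bern}, applied to
$F=\Psi-|x|^2$, gives
\begin{equation}\label{f:D}
\cD:=s\Psi_s\,(s^2\Psi_{zz}-2)-(4\Psi-s^2\Psi_z^2)\le0.
\end{equation}
If $\e=0$, then $s\Psi_z=2\varrho\zeta$ and $s^2\Psi_{zz}=2\lambda$. Using also
\eqref{f:phi2} and \eqref{f:Psirho}, we find
\begin{equation}\label{f:terms}
4\Psi-s^2\Psi_z^2=4\varrho^2m\,\frac{\lambda-1}\lambda,\qquad
s\Psi_s=\frac{\varrho^2m}\lambda\cdot\frac{2\lambda(\lambda-1)-b}{\lambda(\lambda-1)-b}.
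\end{equation}
Therefore
\begin{equation}\label{f:D0}
\cD=2\varrho^2m\,\frac{\lambda-1}\lambda\cdot\frac b{\lambda(\lambda-1)-b}.
\end{equation}
This is positive for $\theta>0$, against \eqref{f:D}.

If $\theta=0$, write $\Psi=\varrho^2h(\zeta,\tau)$, with $h=1-m/\beta+\e W$ and $W=q^2$.
Then
\begin{align*}
\varrho^{-2}\cD
&=\frac{(2h-\beta\zeta h_\zeta+h_\tau)(\beta^2h_{\zeta\zeta}-2)}{\beta-1}
-4h+\beta^2h_\zeta^2\\
&=2\e\,\big(W_\tau+\beta\zeta W_\zeta+\beta mW_{\zeta\zeta}\big)+O(\e^2m),
\end{align*}
where, for $q>0$, $W_\tau=-2m_0'q$, $W_\zeta=-4\zeta q$ and $W_{\zeta\zeta}=8\zeta^2-4q$.
Since $q\le m$, the expression in parentheses is at least $m\,(4\beta(1-2m)-1)$. This
is at least $m$ when $m\le1/4$. So $\cD>0$ for small $\e>0$, again against
\eqref{f:D}.

\smallskip
\emph{Case $m=0$.} Replacing $u$ by $-u$ if necessary, we have $u(x_0)=\phi(r_0)$, where
$r_0=|x_0|$. For $x$ near $x_0$, set $\varrho_0:=\phi^{-1}(u(x))$ and
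$\varrho:=\varrho(u(x),|\nabla u(x)|)$. Then $\varrho_0\le\min\{\varrho,|x|\}$, and both
$\varrho_0$ and $\varrho$ tend to $r_0$ as $x\to x_0$. In case (ii), $q=m$ near $x_0$.
Let
\[
\mu:=2(\lambda-1)-b/\lambda+4\lambda^2\e,
\]
where here and below the coefficients are evaluated at $r_0$. We have
$m=(2\lambda/r_0+o(1))(\varrho-\varrho_0)$, so that integrating \eqref{f:Psirho} gives
\[
|x|^2\ge\Psi(\varrho,u(x))=\varrho_0^2+(\mu+o(1))(\varrho-\varrho_0)^2.
\]
Hence
\begin{gather*}
\phi(|x|)-u(x)\ge\Big(\frac{\mu\phi'}{2r_0}+o(1)\Big)(\varrho-\varrho_0)^2,\\
|\nabla u(x)|-\phi'(|x|)\le\phi'(\varrho)-\phi'(\varrho_0)=(\phi''+o(1))(\varrho-\varrho_0).
\end{gather*}
By \eqref{f:phi2}, the gradient bound in Lemma \ref{l:ridge} holds near $x_0$ whenever
\[
c^2>\frac{2r_0(\phi'')^2}{\mu\phi'}
=\phi''\cdot\frac{2(\lambda-1)-2b/\lambda}{2(\lambda-1)-b/\lambda+4\lambda^2\e}.
\]
The last fraction is less than $1$ if $\theta>0$ or $\e>0$. So Lemma \ref{l:ridge}
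applies, and it contradicts $u(x_0)=\phi(r_0)$.
\end{proof}

To prove Proposition \ref{p:max}, assume $x=0$ and $u(0)=0$, and take $\theta>0$. If the
maximum $K$ of $P$ on $\{r_1\le|y|\le r_2\}$ were positive and attained at an interior
point, this would be a contact point of $u/K$. By Lemma \ref{l:contact}(i), the
maximum is thus attained on the boundary. We conclude by letting $\theta\to0$.\qed

\subsection{Proof of Proposition \ref{p:three}}

We omit the centre $x$, and set $\kappa:=1+1/\beta$, so that $\kappa^\beta\le e$. By
\eqref{f:cones}, $|\nabla u|\le2\beta M(\kappa r)/r$ on $\partial B_r$. So
\eqref{f:Pbounds} gives
\begin{equation}\label{f:kM}
\frac{M(r)}{r^\beta}\le k_\beta(r)\le2\,\frac{M(\kappa r)}{r^\beta}
\le2e\,\frac{M(\kappa r)}{(\kappa r)^\beta}.
\end{equation}
If $r<r_2/\kappa$, the inequality follows from Proposition \ref{p:max} with radii
$r_1/\kappa$ and $r_2/\kappa$, since $2e<6$. Otherwise
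$M(r)r^{-\beta}\le eM(r_2)r_2^{-\beta}$. Finally, if $M(r_1)=0$, then
$M(r)\le6(r/r_2)^\beta M(r_2)$ for every $\beta>1$, and so $M(r)=0$.\qed

\subsection{Proof of Proposition \ref{p:line}}

Assume that $v(0)=0$, and that the nonempty set $Z:=\{P_\beta(\cdot\,;0)=1\}$ is
contained in the axis $\{x'=0\}$, where $x=(x',x_n)$. The points of $Z$ are the contact
points of $v$ for $\theta=\e=0$.

\smallskip
\emph{Step 1: $m=0$ at every point of $Z$.} Suppose that $m>0$ at $x_0\in Z$. Near
$x_0$, the function $f:=\Psi(v,|\nabla v|)-|x|^2$ is nonpositive and vanishes only on
the axis. By Lemma \ref{l:bern}, $2x_0\cdot\nu=s\Psi_z$. Then \eqref{f:terms} gives
\[
|x_0|^2-(x_0\cdot\nu)^2=\varrho^2m\,(\beta-1)/\beta>0,
\]
and hence $\nu'\ne0$. Fix $0<\sigma<|\nu'|^2$, and set $\chi(x):=|x'|^2-\sigma|x-x_0|^2$.

For $\eta>0$, let $x_\eta$ maximize $f+\eta\chi$ in a fixed small closed ball centred at
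$x_0$. Then $0\ge f(x_\eta)\ge-\eta\chi(x_\eta)$. Any limit point of $x_\eta$ as
$\eta\to0$ lies on the axis and satisfies $\chi\ge0$, so it equals $x_0$. Therefore
$f(x_\eta)=o(\eta)$ and $\nabla\chi(x_\eta)=o(1)$. Lemma \ref{l:bern}, applied at $x_\eta$
to $F=\Psi-|x|^2+\eta\chi$, gives
\[
4\Psi-s^2\Psi_z^2+o(\eta)\ge s\Psi_s\,\big(s^2\Psi_{zz}-2+\eta\ddot\chi\big).
\]
By \eqref{f:D0} we have $\cD\equiv0$, so this reduces to
$o(\eta)\ge\eta\,s\Psi_s\ddot\chi$. This is impossible, because $s\Psi_s$ has a positive
limit and $\ddot\chi\to2(|\nu'|^2-\sigma)>0$.

\smallskip
\emph{Step 2: conclusion.} After a scaling $v\mapsto R^{-\beta}v(R\,\cdot)$, we may
assume that $Z$ contains a point $x_0$ with $|x_0|=1$. Let $P^\e$ be the $P$-function
with parameters $\theta=0$ and $\e>0$. It agrees with $P_\beta(\cdot\,;0)$ outside a
fixed compact annulus, since $q=0$ for $|\tau|\ge4$. It converges uniformly to
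$P_\beta(\cdot\,;0)$ as $\e\to0$.

Suppose that $K_\e:=\sup P^\e>1$ along a sequence $\e\to0$. Then the supremum is
attained at a contact point $x_\e$ of $v/K_\e$. At this point $q>0$, since otherwise
$P_\beta(x_\e;0)=K_\e>1$. We have $K_\e\to1$, and the points $x_\e$ accumulate only on
$Z$. By Step 1, the corresponding values of $m$ tend to zero. This contradicts Lemma
\ref{l:contact}(ii).

Hence $P^\e\le1$ for small $\e>0$. But then $x_0$ is a contact point of $v$ for this
$\e$, with $m=0$ and $|x_0|=1$. This again contradicts Lemma \ref{l:contact}(ii).\qed

\subsection{Proof of Proposition \ref{p:entire}}

Let $x\in S$. If $1<\beta'<\beta$, then $k_{\beta'}(x,r)\to0$ as $r\to0$ by
\eqref{f:kM}. So $k_{\beta'}(x,\cdot)$ is nondecreasing, by Proposition \ref{p:max}. If
$\beta'>\beta$, it tends to zero as $r\to\infty$, and so it is nonincreasing. Letting
$\beta'\to\beta$, we find that $k_\beta(x,\cdot)$ is a constant $K(x)$. This constant is
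positive, because $v$ is not constant.

By scaling, $P_\beta(y;x)$ is a fixed continuous function of
\[
\frac{v(y)-v(x)}{|y-x|^\beta}\qquad\text{and}\qquad\frac{|\nabla v(y)|}{|y-x|^{\beta-1}}.
\]
As $|y|\to\infty$ these quotients stay bounded, and they change by $o(1)$ if $x$ is
replaced by another point. Hence $K(x)=\limsup_{|y|\to\infty}P_\beta(y;x)$ does not
depend on $x\in S$. Multiplying $v$ by a constant, we assume that $K=1$. In
particular, $|v(x')-v(x)|\le|x'-x|^\beta$ for $x,x'\in S$, by \eqref{f:Pbounds}.

Let $x\in S$ and $P_\beta(y;x)=1$. The function $\cR_\beta$ is locally Lipschitz in $z$
away from $(0,0)$. So, for $x'\in S$ close to $x$,
\begin{align*}
|y-x'|&\ge\cR_\beta\big(v(y)-v(x'),|\nabla v(y)|\big)\\
&\ge\cR_\beta\big(v(y)-v(x),|\nabla v(y)|\big)-C|x'-x|^\beta=|y-x|-C|x'-x|^\beta.
\end{align*}
Since $\beta>1$, this means that $(y-x)\cdot(x'-x)\le o(|x'-x|)$. By Proposition
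\ref{p:line}, there are thus two linearly independent unit vectors $e_1,e_2$, depending
on $x$, such that
\[
e_i\cdot(x'-x)\le o(|x'-x|)\qquad\text{as }S\ni x'\to x.
\]

Choose in turn a small rational $\eta>0$, linearly independent $f_1,f_2\in\mathbb Q^n$
with $|f_i-e_i|<\eta/2$, and a rational $\delta>0$, so that:
\begin{itemize}
\item[(a)] if $|f_i\cdot\xi|\le\eta|\xi|$ for $i=1,2$, then the orthogonal projection of
$\xi$ onto the span of $f_1,f_2$ has length at most $|\xi|/2$;
\item[(b)] $f_i\cdot(x'-x)\le\eta|x'-x|$ for $i=1,2$ and $x'\in S\cap B_\delta(x)$.
\end{itemize}
This splits $S$ into countably many classes. If $x,x'$ belong to the same class and
$|x-x'|<\delta$, then (b) applies at both points, and so (a) applies to $\xi=x'-x$.
Hence each class is locally contained in a Lipschitz graph over
$\{f_1,f_2\}^\perp$.\qed

\subsection{Proof of Proposition \ref{p:cover}}

Assume that the statement fails for functions $u_k$, sets $G_k$ and parameters
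$\e_k\to0$. We normalize so that $r=1$, $0\in G_k\subset\overline B_2$, $u_k(0)=0$, and
$M(0,1)=1$ for $u_k$. By \eqref{f:pinch} and \eqref{f:c1a}, a subsequence of $u_k$
converges in $C^1_{\rm loc}(\R^n)$ to an infinity harmonic function $v$. For some
$\beta\in[1,N]$, this limit satisfies
\[
\rho^\beta/10\le M(0,\rho)\le10\rho^\beta\qquad\forall\rho>0.
\]
Since $v$ is not constant and $0\in\cC_1(v)$, $v$ is not affine. Hence $\beta>1$:
otherwise \eqref{f:c1a} on large balls would force $\nabla v$ to be constant.

We may also assume that $\overline G_k$ converges in the Hausdorff distance to a
compact set $G$. Let $x\in G$. Passing to the limit in \eqref{f:pinch}, we find an
exponent $\beta'$ such that, for $v$,
\[
\rho^{\beta'}M(x,1)/10\le M(x,\rho)\le10\rho^{\beta'}M(x,1)\qquad\forall\rho>0.
\]
Here $M(x,1)>0$, as $v$ is not constant. Comparing the growth at infinity, we get
$\beta'=\beta$.

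So $G$ is contained in the set $S$ of Proposition \ref{p:entire}, and $\cH^d(G)=0$.
Therefore $G$ is covered by finitely many open balls of radii $2^{-j_i}\le1/2$, with
$\sum_i2^{-j_id}\le1$. For large $k$ these balls cover $G_k$ and their radii exceed
$\e_k$, a contradiction.\qed

\section{Proof of the negative parts of Theorems \ref{t:sard} and \ref{t:tors}}
\label{secex}

We consider a thin slab of variable width. The next proposition shows that the
solution to \eqref{f:tors} inherits the critical points of the width. In this section
$x=(x_1,y)\in\R\times\R^{n-1}$.

\begin{proposition}\label{p:slab}
Let $h:\R^{n-1}\to\R$ have Lipschitz gradient, and let $\{h>0\}$ be bounded. Let $u$
solve \eqref{f:tors} in
\[
\Omega:=\{(x_1,y):\ x_1^2<h(\e y)\}.
\]
If $\e>0$ is small enough then, for every critical point $\bar y$ of $h$ with
$h(\bar y)\ge1$, the point $(0,\bar y/\e)$ is a critical point of $u$, with critical
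value $c_0h(\bar y)^{2/3}$.
\end{proposition}

\begin{proof}
After a translation we may assume that $\bar y=0$. Set $\rho:=\sqrt{h(0)}\ge1$ and
$\kappa:=L\e^2$, where $L>0$ is a Lipschitz constant of $\nabla h$. Then
\[
|h(\e y)-\rho^2|\le q:=\kappa|y|^2.
\]
If $\kappa\le1$, then $B_\rho\subset\Omega$. Since $u\geq0$, the comparison principle
gives
\begin{equation}\label{f:low}
u(x)\ge w(\rho)-w(|x|)\qquad\text{in }B_\rho.
\end{equation}

For the upper bound, write $w=w(x_1)$ and $W:=c_0(\max h)^{2/3}\ge c_0$. In
$\overline\Omega$ we have
\[
w\le W,\qquad u\le W-w,\qquad w\le c_0(\rho^2+q)^{2/3}\le w(\rho)+c_0q,
\]
the second inequality by comparison. Consider
\[
V:=w(\rho)-w+q\,(2W-w)
\]
in $D:=\Omega\cap\{q<1\}$. By the inequalities above, $V\ge0$ on $\overline\Omega$, and
$V\ge W-w\ge u$ where $q=1$. Hence $V\ge u$ on $\partial D$.

At points of $D$ with $x_1\ne0$,
\[
\Dinf V=-(1+q)^3+8\kappa q(1+q)(w')^2(2W-w)+8\kappa^2q(2W-w)^3\le-1-3q+C\kappa q,
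\]
where $C$ depends only on $W$. At points with $x_1=0$, no $C^2$ function touches $V$
from below. So, if $C\kappa\le3$, then $V$ is a supersolution to $-\Dinf V=1$, and
$u\le V$ in $D$.

Together with \eqref{f:low}, this gives $u(x)=w(\rho)+O(|x|^{4/3})$ near the origin.
The conditions imposed on $\e$ do not depend on $\bar y$.
\end{proof}

It remains to choose $h$ with an interval of critical values. Functions of this kind go
back to Whitney \cite{Wh}; we use sums of Cantor sets, as in \cite{Gr}. Let
$\gamma:=8^{-1/2}$, and let $E\subset[0,1]$ be the Cantor set satisfying
$E=\gamma E\cup(1-\gamma+\gamma E)$. Define
\[
g(t):=\int_0^t\dist(\sigma,E)\,d\sigma\qquad\text{for }t\in[0,1],
\]
and extend $g$ by constants outside $[0,1]$. Then $g'$ is Lipschitz and vanishes on
$E$. With $a:=g(1-\gamma)>0$, self-similarity gives
\[
g(\gamma t)=g(t)/8,\qquad g(1-\gamma+\gamma t)=a+g(t)/8\qquad\forall t\in[0,1].
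\]
Therefore
\[
g(E)=\Big\{a\sum_{j\ge0}d_j8^{-j}:\ d_j\in\{0,1\}\Big\}.
\]

For $n\ge4$, let $Q:=[0,1]^{n-1}$ and
\[
h(y):=1+g(y_1)+2g(y_2)+4g(y_3)-\dist(y,Q)^2.
\]
The gradient of $h$ is Lipschitz and vanishes on $E^3\times[0,1]^{n-4}$. Every digit
from $0$ to $7$ has the form $d+2d'+4d''$ with $d,d',d''\in\{0,1\}$. So $h$ maps this set
onto $[1,1+8a]$.

If $\pi$ denotes the projection onto $Q$, then $h(y)=h(\pi y)-|y-\pi y|^2$. Hence
$\{h>0\}$ is bounded and connected, and $0$ is a regular value of $h$. The domain
$\Omega$ of Proposition \ref{p:slab} is therefore bounded, connected and of class
$C^{1,1}$. For small $\e$, every number in $[c_0,\,c_0(1+8a)^{2/3}]$ is a critical value
of $u$. This completes the proof of Theorem \ref{t:tors}.

By Lemma \ref{l:lift}, $u(x)+w(t)$ is infinity harmonic in dimension $n+1\ge5$ and has
the same critical values. This completes the proof of Theorem \ref{t:sard}.\qed

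\medskip
Finally, take $n=2$ and $h(y):=1+g(y)-\dist(y,[0,1])^2$. The same construction gives an
infinity harmonic function in a domain of $\R^3$ with uncountably many critical values.
By Theorem \ref{t:sard}, it is constant on each connected component of its critical set.
So there are uncountably many components, as stated in Remark \ref{r:cantor}.

\end{document}
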